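\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{problem}[equation]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Maximal functions, singular integrals and the Hilbert transform]{On the control of maximal functions and singular integrals by the Hilbert transform in weighted spaces and Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
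Reguera and Scurry showed that, for two weights, boundedness of the Hilbert transform $H$ does not imply boundedness of the maximal operator $M$. We determine how far apart the two operators can be on a single weighted space. On every Banach function space, the norms of $M$ and of each Calder\'on-Zygmund operator are at most a constant times $\|H\|^{3/2}$. For Calder\'on-Zygmund operators this exponent is optimal on $L^p(w)$ for every $1<p<\infty$. For $M$ the optimal exponent on $L^p(w)$ is $1+1/\max(p,2)$. On $L^p(\R;X)$, with $X$ a Banach lattice, there is no power loss: the norm of $H$ and the UMD constant of $X$ agree up to the square root of a logarithm. The classical comparisons of Burkholder and Bourgain are quadratic.
\end{abstract}

\maketitle

\section{Introduction}

The Hardy-Littlewood maximal operator $M$ and the Hilbert transform $H$ are bounded on $L^p(w)$ for the same positive weights \cite{HMW}, and one would like to know whether this reflects a direct relation between them. A conjecture attributed to Muckenhoupt and Wheeden, see \cite{CMP}, proposed such a relation: a two weight bound for $H$ should be equivalent to the same bound for $M$ together with the bound for $M$ between the dual spaces. Reguera and Scurry \cite{RS} disproved both implications, using the measures of Reguera-Thiele \cite{RT} and of Lacey, Sawyer and Uriarte-Tuero \cite{LSU}. What remains of the conjecture is a quantitative question, on spaces where all the operators are bounded.

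\begin{problem}\label{problem}
Suppose that $H$ has norm $K$ on a function space $Y$. How large can the norms of $M$ and of other singular integrals on $Y$ be? Are they at most a constant multiple of $K$?
\end{problem}

Two classes of spaces are of particular interest. The first is $Y=L^p(w)$. Since $[w]_{A_p}\lesssim K^p$, the sharp theorems of Buckley \cite{Buc} and Hyt\"onen \cite{Hy} give the bound $K^{p'}$ for $M$ and $K^{\max(p,p')}$ for Calder\'on-Zygmund operators. Rutsky \cite{Ru} proved that boundedness of $H$ implies boundedness of $M$ on general Banach function spaces. Nieraeth \cite[Theorem A]{Ni} obtained the bound $K^2$ for sparse operators, and hence for $M$ and all Calder\'on-Zygmund operators, on order continuous spaces. The converse implication on concave spaces is a recent theorem of Lerner \cite{Le26}.

The second class is $L^p(\R;X)$ for a Banach space $X$. Write $\hbar_{p,X}$ for the norm of $H$ on this space and $\beta_{p,X}$ for the UMD constant, the supremum of the norms of $\pm1$ martingale transforms. The theorems of Burkholder \cite{Bu83} and Bourgain \cite{Bo83} give
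\begin{equation}\label{e.BB}
\hbar_{p,X}\lesssim\beta_{p,X}^2,\qquad \beta_{p,X}\lesssim\hbar_{p,X}^2 .
\end{equation}
Whether the squares can be dropped is a well known question, see \cite{Bu01} and the list of problems in \cite{HNVW}. Bounds linear in $\beta_{p,X}$ are available for even kernels \cite{GMS,PS}, and $\hbar_{p,X}$ is comparable to the norm of a dyadic shift \cite{DP}. When $X$ is a UMD function space, $M$ also acts boundedly on $L^p(\R;X)$ \cite{Bo84,RdF86}, and the bound of Kalton, Lorist and Weis \cite{KLW} is again quadratic in the UMD constant.

We now state our results; notation is fixed in Section 2. The first two theorems solve Problem \ref{problem} for weighted Lebesgue spaces and for the class of all Banach function spaces. We write $T_\tau$ for the Fourier multiplier with symbol $|\xi|^{-i\tau}$, which is a Calder\'on-Zygmund operator.

\begin{theorem}\label{t.lower}
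There is $\tau>0$ with the following property. Let $1<p<\infty$ and $r=\max(p,2)$. For every integer $N\ge10$ there are weights $w_N,\tilde w_N\in A_p$ such that, with constants depending only on $p$,
\begin{align*}
\|H\|_{L^p(w_N)}&\lesssim N, & \|M\|_{L^p(w_N)}&\gtrsim N^{1+1/r},\\
\|H\|_{L^p(\tilde w_N)}&\lesssim N, & \|T_\tau\|_{L^p(\tilde w_N)}&\gtrsim N^{3/2}.
\end{align*}
\end{theorem}

\begin{theorem}\label{t.upper}
For every Banach function space $Y$ over $\R$ and every Calder\'on-Zygmund operator $T$,
\begin{equation}\label{e.32}
\|M\|_Y\le C\|H\|_Y^{3/2},\qquad \|T\|_Y\le C_T\|H\|_Y^{3/2}.
\end{equation}
For $1<p<\infty$ and every weight $w$,
\begin{equation}\label{e.Mp}
\|M\|_{L^p(w)}\le C_p\|H\|_{L^p(w)}^{1+1/\max(p,2)}.
\end{equation}
\end{theorem}

For lattice valued functions the answer is quite different. Put $\ell(t)=\log(e+t)$.

\begin{theorem}\label{t.lattice}
Let $X$ be a Banach function space over any $\sigma$-finite measure space, and let $1<p<\infty$. Then, with an absolute constant $C$,
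\begin{equation}\label{e.linear}
\hbar_{p,X}\le C\beta_{p,X}\,\ell(\beta_{p,X})^{1/2},\qquad
\beta_{p,X}\le C\hbar_{p,X}\,\ell(\hbar_{p,X})^{1/2}.
\end{equation}
Moreover, if $\kappa=\min(\beta_{p,X},\hbar_{p,X})$ and $T$ is a Calder\'on-Zygmund operator, then
\begin{equation}\label{e.latticeMT}
\|M\|_{L^p(\R;X)}\le C\kappa\,\ell(\kappa)^{1/2},\qquad
\|T\|_{L^p(\R;X)}\le C_T\,\kappa\,\ell(\kappa)^{3/2}.
\end{equation}
\end{theorem}

Separable reflexive Banach lattices are function spaces \cite[Theorem 1.b.14]{LT}, so \eqref{e.linear} holds for all Banach lattices. We know of no earlier improvement of the exponents in \eqref{e.BB} for this class. We do not know whether the logarithm can be removed, and our method says nothing about spaces without a lattice structure.

Theorem \ref{t.lattice} is deduced from a scalar weighted result. It says that the necessity half of the Muckenhoupt-Wheeden conjecture becomes true for one weight, up to a logarithm, when $H$ is replaced by a square function $S$. The forms $\Lambda$ and $\Lambda_\cS$, defined in \eqref{e.forms}, dominate martingale transforms and sparse operators respectively.

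\begin{theorem}\label{t.square}
Let $w$ be a weight on $[0,1)$ and $\sigma=1/w$. Suppose that $\|S\|_{L^2(w)}\le K$ and $\|S\|_{L^2(\sigma)}\le K$. Then, with absolute constants,
\begin{align}
\Lambda(f,g)&\lesssim K\ell(K)^{1/2}\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)},\label{e.sqL}\\
\|M_\cQ f\|_{L^2(w)}&\lesssim K\ell(K)^{1/2}\|f\|_{L^2(w)},\label{e.sqM}\\
\Lambda_\cS(f,g)&\lesssim C_0K\ell(K)^{3/2}\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)},\label{e.sqS}
\end{align}
where $\cS$ is any $C_0$-sparse family.
\end{theorem}

The weights in Theorem \ref{t.lower} use the idea of \cite{LSU}, also exploited in \cite{RS}, of placing mass at the zeros of the Hilbert transform of the Cantor measure. We carry it out inside the class $A_p$, and the martingale cotype of $L^p$ produces the exponent $r$. The resulting power loss contrasts with the control of $H$ by maximal operators, where the known loss is logarithmic \cite{LOP,LNO}.

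Theorem \ref{t.upper} comes from the observation that the norm of $H$ controls the $A_\infty$ characteristics linearly, combined with the mixed bounds of Hyt\"onen and P\'erez \cite{HP}. To pass from weights to general spaces we use a factorization principle of Rubio de Francia \cite{RdF87} and Kalton-Lorist-Weis \cite{KLW}, as Nieraeth does in \cite{Ni}. The proof of Theorem \ref{t.square} starts from the decomposition of Nazarov, Treil and Volberg \cite{NTV} and, in the spirit of Lacey-Petermichl-Reguera \cite{LPR}, sorts intervals by the density of the weight. The main point is that only about $\log K$ consecutive densities interact.

Section 2 collects definitions and quoted results. The weights $w_N$ are built in Section 3, and Theorem \ref{t.lower} is proved in Section 4. Sections 5, 6 and 7 contain the proofs of Theorems \ref{t.upper}, \ref{t.square} and \ref{t.lattice}, in this order.

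\section{Initial concepts}

Banach spaces are real, and operators with complex kernels are handled through their real and imaginary parts. A weight is a measurable function with $0<w<\infty$ a.e. We write $w(F)=\int_Fw$ and $\av f_I=|I|^{-1}\int_If$, and we let $\av f^w_I=w(I)^{-1}\int_Ifw$. Our operators are
\[
Mf(x)=\sup_{I\ni x}\av{|f|}_I,\qquad Hf(x)=\frac1\pi\,\mathrm{p.v.}\int_\R\frac{f(y)}{y-x}\,dy .
\]
A Calder\'on-Zygmund operator is an $L^2(\R)$-bounded operator whose kernel satisfies the standard size and H\"older estimates.

A Banach function space $Y$ is a Banach space of measurable functions with the ideal and Fatou properties which contains an a.e.\ positive function. Its associate space $Y'$ has the same properties, and $\|f\|_Y=\sup\{\int|fg|:\|g\|_{Y'}\le1\}$. For an operator $T$ defined on $L^2$, $\|T\|_Y$ is the best constant in $\|Tf\|_Y\le C\|f\|_Y$ for $f\in Y\cap L^2$. On $L^p(\R;X)$, operators act in the real variable with the other variable fixed.

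With $\sigma=w^{1-p'}$, set
\[
[w]_{A_p}=\sup_I\av w_I\av\sigma_I^{p-1},\quad [w]_{A_1}=\Big\|\frac{Mw}w\Big\|_\infty,\quad [w]_{A_\infty}=\sup_I\frac1{w(I)}\int_IM(w1_I).
\]
The first two estimates below are from \cite{HP} and the third is from \cite{LOP}.

\begin{theorem}
For $1<p<\infty$ and every Calder\'on-Zygmund operator $T$,
\begin{align}
\|M\|_{L^p(w)}&\le C_p\big([w]_{A_p}[\sigma]_{A_\infty}\big)^{1/p},\label{e.HPM}\\
\|T\|_{L^2(w)}&\le C_T[w]_{A_2}^{1/2}\big([w]_{A_\infty}+[1/w]_{A_\infty}\big)^{1/2},\label{e.HPT}\\
\|H\|_{L^p(w)}&\le C_p[w]_{A_1}.\label{e.LOP}
\end{align}
\end{theorem}

Let $\cQ$ be the family of intervals $[j4^{-k},(j+1)4^{-k})\subseteq[0,1)$. Each $I\in\cQ$ has four children. Let $D_If$ be the function equal to $\av f_J-\av f_I$ on each child $J$ of $I$ and to zero off $I$. Put $\delta_If=\av{|D_If|^2}_I^{1/2}$, so that $|D_If|\le2\delta_If$. Define
\[
Sf=\Big(\av f_{[0,1)}^2+\sum_{I\in\cQ}(\delta_If)^21_I\Big)^{1/2},\qquad M_\cQ f=\sup_{I\in\cQ}\av{|f|}_I1_I .
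\]
A family $\cS\subset\cQ$ is $C_0$-sparse if $\sum_{J\in\cS,\,J\subseteq I}|J|\le C_0|I|$ for all $I\in\cQ$. We set
\begin{equation}\label{e.forms}
\Lambda(f,g)=\sum_{I\in\cQ}\delta_If\,\delta_Ig\,|I|,\qquad \Lambda_\cS(f,g)=\sum_{I\in\cS}\av{|f|}_I\av{|g|}_I|I|.
\end{equation}
We will use the Carleson embedding theorem and its bilinear version \cite{NTV,LSUpos}.

\begin{theorem}\label{t.embed}
Let $w,\sigma$ be integrable weights on $[0,1)$ and let $\alpha_J\ge0$ for $J\in\cQ$.

\textup{(a)} If $\sum_{J\subseteq I}\alpha_J\le A\,w(I)$ for all $I\in\cQ$, then $\sum_J\alpha_J(\av\psi_J^w)^2\le4A\|\psi\|_{L^2(w)}^2$.

\textup{(b)} Suppose that for all $I\in\cQ$
\begin{equation}\label{e.testing}
\int\Big(\sum_{J\subseteq I}\frac{\alpha_J}{w(J)}1_J\Big)^2w\le A^2\sigma(I),
\end{equation}
and that the same holds with $w$ and $\sigma$ interchanged. Then
\[
\sum_J\alpha_J|\av\phi_J^\sigma\av\psi_J^w|\lesssim A\|\phi\|_{L^2(\sigma)}\|\psi\|_{L^2(w)}.
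\]
\end{theorem}

\section{Construction of weights $w_N$}

In this section and the next, $1<p<\infty$ is fixed, $r=\max(p,2)$, and constants may depend on $p$ but not on $N$. We put
\[
\lambda=3/2,\qquad q=1-1/N,\qquad \epsilon=N^{-p/r'}.
\]
Note that $\lambda q\ge4/3$, and that $q^n\approx1$ for $0\le n\le2N$.

Let $E$ be the middle thirds Cantor set and $\gamma$ the Cantor measure. Let $\cI_n$, $n\ge0$, be the family of the $2^n$ closed intervals of length $3^{-n}$ in its construction, and let $G_I$ be the open middle third of $I$. An interval of length $3^{-j}$ has $\gamma$-measure $O(2^{-j})$, so
\begin{equation}\label{e.tail}
\int_{|y-x|\ge3^{-n}}\frac{d\gamma(y)}{|y-x|}\lesssim\lambda^n\qquad(x\in\R,\ n\ge0).
\end{equation}

\begin{lemma}
There is an absolute constant $c_0>0$ such that, for each $I\in\cI_n$, the function $H\gamma$ has a zero $z_I\in G_I$ with $\dist(z_I,E)\ge2c_03^{-n}$.
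\end{lemma}

\begin{proof}
Let $G_I=(a,b)$, $m\ge n+2$ and $x=a+3^{-m}$. The interval of $\cI_m$ ending at $a$ contributes at most $-\lambda^m/2$ to $\pi H\gamma(x)$, and the remaining mass to the left of $x$ contributes negatively. By \eqref{e.tail}, the mass to the right contributes $O(\lambda^n)$. So $H\gamma(a+3^{-m})<0$ when $m-n$ is a large absolute constant. In the same way $H\gamma(b-3^{-m})>0$, and there is a zero in between.
\end{proof}

For $I\in\cI_n$, let $Z_I$ be the interval with center $z_I$ and length $2c_0\epsilon3^{-n}$. Its points are at distance between $c_03^{-n}$ and $3^{-n}$ from $E$. Put $Z_n=\bigcup_{I\in\cI_n}Z_I$ and $Z=\bigcup_{n<N}Z_n$. Next let
\[
V_0=\{x:\dist(x,E)>1/3\},\qquad V_m=\{x:3^{-m-1}<\dist(x,E)\le3^{-m}\}\quad(m\ge1),
\]
and define
\begin{equation}\label{e.weights}
u=\sum_{m\ge0}(\lambda q)^m1_{V_m},\qquad v=u^{1-p},\qquad w_N=(1+N^p1_Z)\,v .
\end{equation}
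For $I\in\cI_n$ with $n<N$ we have
\begin{equation}\label{e.vZ}
u\approx(\lambda q)^n\approx\lambda^n\ \text{ on }Z_I,\qquad v(Z_I)\approx\epsilon\,2^{-n}\lambda^{-np}.
\end{equation}

\begin{lemma}\label{l.A1}
If $Q$ is an interval with $|Q|\le3^{-n}$, $n\ge0$, then $u(Q)\lesssim N2^{-n}q^n$. Moreover, $[u]_{A_1}\lesssim N$.
\end{lemma}

\begin{proof}
The sets $V_m$ with $m\le n$ together contribute at most $3^{-n}(\lambda q)^n=2^{-n}q^n$ to $u(Q)$. For $m>n$, the set $Q\cap V_m$ is covered by $O(2^{m-n})$ intervals $3L$ with $L\in\cI_m$, so it contributes $O(2^{-n}q^m)$. Summing gives the first claim.

Let $3^{-n-1}<|Q|\le3^{-n}$. If $\dist(Q,E)\ge|Q|$, then $u$ is comparable to a constant on $Q$. Otherwise $u\gtrsim(\lambda q)^n$ on $Q$, while $\av u_Q\lesssim N(\lambda q)^n$. Finally, if $|Q|>1$ then $\av u_Q\lesssim N$, and $u\ge1$ a.e.
\end{proof}

In particular $v$ and $w_N$ belong to $A_p$. For $\psi\in L^p(\gamma)$ and $I\in\cI_n$, let $I=I_n\subset I_{n-1}\subset\dots\subset I_0$ be the ancestors of $I$, let $I_{n+1}=\emptyset$, and put $\psi^*(I)=\max_{j\le n}2^j\int_{I_j}|\psi|\,d\gamma$. Doob's inequality gives
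\begin{equation}\label{e.doob}
\sum_{I\in\cI_n}2^{-n}\psi^*(I)^p\lesssim\|\psi\|_{L^p(\gamma)}^p .
\end{equation}
If $x\in Z_I$ and $y\in E\cap I_j\setminus I_{j+1}$, then $|y-x|\gtrsim3^{-j}$. Summing a geometric series, we get
\begin{equation}\label{e.poisson}
\int_{E\setminus I_{k+1}}\frac{|\psi(y)|}{|y-x|^2}\,d\gamma(y)\lesssim3^k\lambda^k\psi^*(I)\qquad(x\in Z_I,\ 0\le k\le n).
\end{equation}
The next lemma is where the choice of the points $z_I$ is used.

\begin{lemma}\label{l.cancel}
For all $\phi\in L^p(\gamma)$ we have $\|H(\phi\gamma)\|_{L^p(Z,v)}\lesssim N^{-1/p'}\|\phi\|_{L^p(\gamma)}$.
\end{lemma}

\begin{proof}
For $L\in\cI_k$, let $\eta_L$ be $1$ and $-1$ on the two intervals of $\cI_{k+1}$ inside $L$, and zero elsewhere. Expand $\phi=\int\phi\,d\gamma+\sum_kd_k$, where $d_k=\sum_{L\in\cI_k}c_L\eta_L$. The martingale square function inequality implies
\begin{equation}\label{e.cotype}
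\Big(\sum_k\|d_k\|_{L^p(\gamma)}^r\Big)^{1/r}\lesssim\|\phi\|_{L^p(\gamma)} .
\end{equation}
Here one uses $\ell^2\subset\ell^p$ if $p\ge2$, and Minkowski's inequality if $p\le2$.

Fix $I\in\cI_n$ and $x\in Z_I$. With $\phi_I=2^n\int_I\phi\,d\gamma$, we have
\[
\phi=\phi_I+\sum_{k<n}c_{I_k}\big(\eta_{I_k}-\eta_{I_k}|_I\big)+\sum_k\ \sum_{L\in\cI_k\setminus\{I_0,\dots,I_{n-1}\}}c_L\eta_L .
\]
We estimate the contribution of each of the three terms to $H(\phi\gamma)(x)$.

By \eqref{e.poisson}, the derivative of $H\gamma$ is $O(3^n\lambda^n)$ on $Z_I$. Since $H\gamma(z_I)=0$, the constant $\phi_I$ contributes $O(\epsilon\lambda^n\phi^*(I))$.

The function $\eta_{I_k}-\eta_{I_k}|_I$ is bounded by $2$ and vanishes on $I_{k+1}$, and $|c_{I_k}|\le d_k^*(I)$. By \eqref{e.tail}, the $k$th summand of the second term contributes $O(\lambda^kd_k^*(I))$.

For $L$ in the third term, $\eta_L\gamma$ has total mass zero and $\dist(x,L\cap E)\gtrsim3^{-k}$. Hence
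\[
|H(\eta_L\gamma)(x)|\lesssim3^{-k}\int_L\frac{d\gamma(y)}{|y-x|^2}.
\]
By \eqref{e.poisson}, generation $k$ contributes $O(\lambda^kd_k^*(I))$ if $k<n$, and $O(3^{n-k}\lambda^nd_k^*(I))$ if $k\ge n$.

Altogether,
\[
\lambda^{-n}|H(\phi\gamma)(x)|\lesssim\epsilon\,\phi^*(I)+\sum_k\lambda^{-|k-n|}d_k^*(I).
\]
By \eqref{e.vZ} and \eqref{e.doob}, for $n<N$,
\[
\|H(\phi\gamma)\|_{L^p(Z_n,v)}\lesssim\epsilon^{1/p}\Big(\epsilon\|\phi\|_{L^p(\gamma)}+\sum_k\lambda^{-|k-n|}\|d_k\|_{L^p(\gamma)}\Big).
\]
Take the $\ell^p$ norm over $n<N$. The inequalities of H\"older and Young, together with \eqref{e.cotype}, bound it by a constant times
\[
\epsilon^{1/p}\big(\epsilon N^{1/p}+N^{1/p-1/r}\big)\|\phi\|_{L^p(\gamma)}.
\]
As $\epsilon\le N^{-1/2}\le N^{-1/r}$ and $\epsilon^{1/p}=N^{-1/r'}$, this is at most $2N^{-1/p'}\|\phi\|_{L^p(\gamma)}$.
\end{proof}

\section{One weight case: Proof of Theorem \ref{t.lower}}

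\subsection{Upper bound for the Hilbert transform}

\begin{proposition}\label{p.H}
We have $\|H\|_{L^p(w_N)}\lesssim N$.
\end{proposition}

\begin{proof}
By duality, \eqref{e.LOP} and Lemma \ref{l.A1}, $\|H\|_{L^p(v)}=\|H\|_{L^{p'}(u)}\lesssim N$. In view of \eqref{e.weights}, it remains to prove
\begin{equation}\label{e.restricted}
\|Hh\|_{L^p(Z,v)}\lesssim\|h\|_{L^p(v)} .
\end{equation}
By density we may take $h$ bounded, compactly supported, and zero outside finitely many $V_m$. Let $h_m=h1_{V_m}$ and
\[
t_m=\|h_m\|_{L^p(v)}=(\lambda q)^{-m/p'}\|h_m\|_{L^p},\qquad\text{so that}\quad\|t\|_{\ell^p}=\|h\|_{L^p(v)}.
\]
For $m\ge1$, partition $V_m$ into sets $V_L\subset3L$, $L\in\cI_m$, and put
\[
\phi_m=\sum_{L\in\cI_m}2^m\Big(\int_{V_L}h\Big)1_L,\qquad\psi_m=\sum_{L\in\cI_m}2^m\Big(\int_{V_L}|h|\Big)1_L .
\]
H\"older's inequality on each $V_L$ gives
\begin{equation}\label{e.psim}
\|\phi_m\|_{L^p(\gamma)}\le\|\psi_m\|_{L^p(\gamma)}\lesssim\lambda^{-m/p'}\|h_m\|_{L^p}=q^{m/p'}t_m .
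\end{equation}
Fix $m_0$ with $3^{-m_0}\le c_0/10$. On $Z_n$ we have $|Hh|\le F_1+F_2+F_3$, where
\[
F_1=\sum_{m\le n+m_0}|Hh_m|,\qquad F_2=\sum_{m>n+m_0}|H(h_m-\phi_m\gamma)|,\qquad F_3=\sum_{m\ge1}|H(\phi_m\gamma)| .
\]

The unweighted bound for $H$ and \eqref{e.vZ} give
\[
\|F_1\|_{L^p(Z_n,v)}\lesssim\sum_{m\le n+m_0}(\lambda q)^{(m-n)/p'}t_m .
\]

For $F_2$, note that $h1_{V_L}\,dx-\phi_m1_L\,d\gamma$ is supported in $3L$, has total mass zero, and has variation at most $2\int_L\psi_m\,d\gamma$. A point $x\in Z_I$, $I\in\cI_n$, is at distance at least $10\cdot3^{-m}$ from $E$. Therefore, by \eqref{e.poisson},
\[
|H(h_m-\phi_m\gamma)(x)|\lesssim3^{-m}\int\frac{\psi_m(y)}{|y-x|^2}\,d\gamma(y)\lesssim3^{n-m}\lambda^n\psi_m^*(I).
\]
By \eqref{e.vZ}, \eqref{e.doob} and \eqref{e.psim}, it follows that $\|F_2\|_{L^p(Z_n,v)}\lesssim\sum_{m>n}3^{n-m}t_m$. Young's inequality now shows that $F_1$ and $F_2$ have norm $O(\|t\|_{\ell^p})$ in $L^p(Z,v)$.

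Finally, Lemma \ref{l.cancel}, \eqref{e.psim} and $\sum_{m\ge0}q^m=N$ give
\[
\|F_3\|_{L^p(Z,v)}\lesssim N^{-1/p'}\sum_mq^{m/p'}t_m\le\|t\|_{\ell^p}.\qedhere
\]
\end{proof}

\subsection{Lower bound for the Maximal function and for $T_\tau$}

\begin{proposition}\label{p.M}
For a small absolute constant $\tau>0$, both $M$ and $T_\tau$ have norm $\gtrsim N^{1+1/r}$ on $L^p(w_N)$.
\end{proposition}

\begin{proof}
Let $W$ be the union of the gaps $G_L$ with $L\in\cI_m$ and $N\le m<2N$, and let $f=u1_W$. Since $W\cap Z=\emptyset$, Lemma \ref{l.A1} gives $\|f\|^p_{L^p(w_N)}=u(W)\lesssim N$. Let $I\in\cI_n$, $n<N$, and $x\in Z_I$. On $G_L$ we have $u\ge(\lambda q)^m$, so
\[
\int_If\ge\sum_{N\le m<2N}2^{m-n}3^{-m-1}(\lambda q)^m\gtrsim N2^{-n}.
\]
Thus $Mf(x)\gtrsim N\lambda^n$.

The kernel of $T_\tau$ is $c_\tau|x-y|^{-1+i\tau}$ with $c_\tau\ne0$, and $f$ vanishes within distance $c_03^{-n}$ of $x$. Using $|s^{i\tau}-1|\le\tau|\log s|$ with $s=3^n|x-y|$, we obtain
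\[
\frac{|T_\tau f(x)|}{|c_\tau|}\ge\int\frac{f(y)}{|x-y|}\,dy-\tau\int\frac{f(y)\,|\log(3^n|x-y|)|}{|x-y|}\,dy .
\]
The first integral is $\gtrsim N\lambda^n$. In the second, split the domain into the regions $|x-y|\approx3^{-j}$ with $0\le j\le n+C$. By Lemma \ref{l.A1}, this integral is $\lesssim\sum_j(1+|n-j|)N\lambda^j\lesssim N\lambda^n$. These constants are absolute, so $|T_\tau f(x)|\gtrsim N\lambda^n$ for a small fixed $\tau$.

By \eqref{e.vZ}, the $p$th powers of the $L^p(w_N)$ norms of $Mf$ and $T_\tau f$ are at least a constant times
\[
N^p\sum_{n<N}\sum_{I\in\cI_n}(N\lambda^n)^pv(Z_I)\approx N^{2p+1}\epsilon .
\]
Both operator norms are therefore $\gtrsim N^2\epsilon^{1/p}=N^{1+1/r}$.
\end{proof}

Propositions \ref{p.H} and \ref{p.M} prove the assertions about $w_N$. If $p\le2$, we take $\tilde w_N=w_N$. If $p>2$, we take $\tilde w_N=w^{1-p}$, where $w$ is the weight \eqref{e.weights} built for the exponent $p'$. The kernels of $H$ and $T_\tau$ are odd and even respectively, so the required bounds follow by duality. Theorem \ref{t.lower} is proved.

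\section{Function space case: Proof of Theorem \ref{t.upper}}

\subsection{The Hilbert transform controls the $A_\infty$ characteristics}

The first lemma is a local form of M.~Riesz's converse to the $L\log L$ theorem. It matters that the integral on the right is taken over $I$ itself, because we cannot afford a doubling constant.

\begin{lemma}\label{l.riesz}
If $f\ge0$ is bounded and supported in an interval $I$, then $\int_IMf\lesssim\int_I|Hf|+\int f$.
\end{lemma}

\begin{proof}
We may take $I=[-1,1]$. Denote the right side by $B$. From
\[
\pi\int_Ix\,Hf(x)\,dx=\int f(y)\Big(y\log\frac{1+y}{1-y}-2\Big)dy
\]
and $f\ge0$ we get $\int f(y)\log\frac1{1-|y|}\,dy\lesssim B$. Integrating the kernel, we deduce $\int_{1<|x|<3}|Hf|\lesssim B$. The function $a=f-\av f_I1_I$ has mean zero, so $|Ha(x)|\lesssim x^{-2}\int f$ for $|x|\ge3$. Hence $\|a\|_1+\|Ha\|_1\lesssim B$.

Let $P_t$ be the Poisson kernel. The Hardy-Littlewood maximal theorem for the Hardy space $H^1$ gives $\|\sup_t|P_t*a|\|_1\lesssim B$. Since $f\ge0$, we have $Mf\lesssim\sup_tP_t*f\le\sup_t|P_t*a|+\av f_I$, and the lemma follows.
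\end{proof}

\begin{proposition}\label{p.Ainf}
Let $K=\|H\|_{L^p(w)}<\infty$ and $\sigma=w^{1-p'}$. Then
\[
[w]_{A_p}^{1/p}+[w]_{A_\infty}+[\sigma]_{A_\infty}\lesssim K .
\]
\end{proposition}

\begin{proof}
Fix $I$ and let $f=\min(\sigma,n)1_I$, so that $f^pw\le f$. Cut $I$ into two intervals $I_1,I_2$ on which $f$ has equal integrals. On $I_2$ we have $|H(f1_{I_1})|\ge\av f_I/2\pi$. Therefore $(\av f_I/2\pi)^pw(I_2)\le K^p\int_{I_1}f$. Adding the symmetric inequality and letting $n\to\infty$ gives $[w]_{A_p}\le(2\pi K)^p$. In particular $K\gtrsim1$.

By H\"older's inequality,
\[
\int_I|Hf|\le\|Hf\|_{L^p(w)}\,\sigma(I)^{1/p'}\le K\sigma(I).
\]
Lemma \ref{l.riesz} and monotone convergence give $[\sigma]_{A_\infty}\lesssim K$. Since $\|H\|_{L^{p'}(\sigma)}=K$, the same argument applies to $w$.
\end{proof}

Together with \eqref{e.HPM} and \eqref{e.HPT}, this proves \eqref{e.Mp} for $p\ge2$, and \eqref{e.32} for $Y=L^2(w)$.

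\subsection{From weights to function spaces}

The following is a version of the factorization theorems in \cite{RdF87,KLW}. We include a variational proof, which needs neither convexity nor order continuity. Here $\mathcal H$ is $\R$ or $\ell^2$, and $|h|$ is the pointwise norm of an $\mathcal H$-valued function $h$.

\begin{lemma}\label{l.factor}
Let $Y$ be a Banach function space over $\Omega$. Let $R$ be a bounded linear operator on $L^2(\Omega;\mathcal H)$ such that $\||Rh|\|_Y\le K\||h|\|_Y$ whenever $|h|\in Y\cap L^2$. For all nonzero $f\in Y$ and $g\in Y'$ there is a weight $v$ on $\Omega$ such that
\begin{gather*}
\||Rh|\|_{L^2(v)}\le4K\||h|\|_{L^2(v)}\qquad\text{for all }h\in L^2(\Omega;\mathcal H),\\
\|f\|_{L^2(v)}\|g\|_{L^2(1/v)}\le4\|f\|_Y\|g\|_{Y'} .
\end{gather*}
\end{lemma}

\begin{proof}
Call $h$ admissible if $|h|\in Y\cap L^2$. Replace $R$ by $R/2K$. The Krivine-Grothendieck theorem \cite[Theorem 1.f.14]{LT}, whose constant is less than $2$, applied in the lattice $Y(\mathcal H)$ gives
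\[
\Big\|\Big(\sum_j|Rh_j|^2\Big)^{1/2}\Big\|_Y\le\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_Y
\]
for finite admissible families. Enlarging $|f|$ and $|g|$ slightly and normalizing, we may assume that $f,g>0$ a.e.\ and that both have norm $1$, provided we prove the last inequality of the lemma with constant $2$.

Let $\cG$ be the set of measurable $z\ge0$ for which there is a finite admissible family with
\[
z+4\sum_j|h_j|^2\le f^2+\sum_j|Rh_j|^2 .
\]
This set is convex and contains $f^2$. If $t=\|(\sum|h_j|^2)^{1/2}\|_Y$, the inequality gives $2t\le1+t$. So $t\le1$ and $\|\sqrt z\|_Y\le2$. Hence $m=\sup_{z\in\cG}\int g\sqrt z\le2$.

Let $(z_n)$ be a maximizing sequence. The triangle inequality in $\R^2$ gives
\[
\Big(\int g\frac{\sqrt{z_n}+\sqrt{z_k}}2\Big)^2+\Big(\int g\frac{|\sqrt{z_n}-\sqrt{z_k}|}2\Big)^2\le\Big(\int g\sqrt{\frac{z_n+z_k}2}\Big)^2\le m^2 .
\]
Thus $(\sqrt{z_n})$ is Cauchy in $L^1(g)$. Along a subsequence, $z_n\to z_*$ a.e., and $\int g\sqrt{z_*}=m$.

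Suppose that, for all small $s>0$, the function $z_*+s\zeta$ is an a.e.\ limit of elements of $\cG$. Then $\int g\sqrt{z_*+s\zeta}\le m$ by Fatou's lemma. The quotients $(\sqrt{z_*+s\zeta}-\sqrt{z_*})/s$ increase as $s\downarrow0$, so monotone convergence gives
\begin{equation}\label{e.variation}
\int g\,\zeta/\sqrt{z_*}\le0 .
\end{equation}
First take $\zeta=f^2-z_*$. This shows that $z_*>0$ a.e., and that the weight $v=g/\sqrt{z_*}$ satisfies $\int f^2v\le\int z_*v=m$. Also $\int g^2/v=m$. Hence $\|f\|_{L^2(v)}\|g\|_{L^2(1/v)}\le2$.

Next let $h$ be admissible with $|h|^2\le z_*$, and put $h_n=h1_{\{z_n\ge z_*/2\}}$. Then $h_n\to h$ a.e.\ and in $L^2$, so $Rh_n\to Rh$ a.e.\ along a subsequence. For $s\le1/8$, the function $z_n+s(|Rh_n|^2-4|h_n|^2)$ is nonnegative. It belongs to $\cG$, as one sees by adding $\sqrt s\,h_n$ to the family attached to $z_n$. So \eqref{e.variation} applies to $\zeta=|Rh|^2-4|h|^2$ and gives $\int|Rh|^2v\le4\int|h|^2v$.

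For general $h\in L^2$, apply this, by homogeneity, to the restriction of $h$ to the set $\{|h|\le n\min(f,\sqrt{z_*})\}$, and use Fatou's lemma.
\end{proof}

We can now finish the proof of Theorem \ref{t.upper}. Let $T$ be $M$ or a Calder\'on-Zygmund operator, let $f\in Y\cap L^2$ and $g\in Y'$, and apply Lemma \ref{l.factor} with $R=H$. Then $\|H\|_{L^2(v)}\le4\|H\|_Y$, and the case already proved gives
\[
\int|Tf||g|\le\|T\|_{L^2(v)}\|f\|_{L^2(v)}\|g\|_{L^2(1/v)}\lesssim\|H\|_Y^{3/2}\|f\|_Y\|g\|_{Y'} .
\]
This is \eqref{e.32}, and it contains \eqref{e.Mp} for $p<2$.

\section{Square function case: Proof of Theorem \ref{t.square}}

All intervals in this section belong to $\cQ$, and we write $\|\cdot\|_w$ for the norm of $L^2(w)$. Testing $S$ on $\min(\sigma,n)$ and keeping only the mean gives $1\le\av w_{[0,1)}\av\sigma_{[0,1)}\le K^2$. So both weights are integrable, and by Fatou's lemma the bounds for $S$ hold on all of $L^2(w)$ and $L^2(\sigma)$.

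Now test on $\sigma1_I$. If $P$ is the parent of $I$, then $(\delta_P(\sigma1_I))^2=\frac3{16}\av\sigma_I^2$. We obtain
\begin{equation}\label{e.basic}
\sum_{J\subseteq I}(\delta_J\sigma)^2w(J)\le K^2\sigma(I),\qquad1\le\av w_I\av\sigma_I\le6K^2 .
\end{equation}

\subsection{The testing conditions}

\begin{lemma}\label{l.orth}
Let $\cB_b\subset\cQ$ for $b\in\mathbb Z$, and let $\alpha_J\ge0$. Suppose that
\begin{equation}\label{e.packing}
\sum_{J\in\cB_b,\ J\subseteq L}\alpha_J\le A2^{-b}w(L)\qquad\text{for all }L\in\cB_b .
\end{equation}
Put $U_b=\sum_{J\in\cB_b}\alpha_Jw(J)^{-1}1_J$ and $\Omega_b=\bigcup_{J\in\cB_b}J$. Then, for every $n\ge0$,
\[
\sum_{|b-b'|\ge n}\int U_bU_{b'}w\lesssim2^{-n/3}A^2\sum_b4^{-b}w(\Omega_b).
\]
\end{lemma}

\begin{proof}
Expand the cube and use \eqref{e.packing} three times:
\[
\int U_b^3w\le6\sum_{J_1\supseteq J_2\supseteq J_3}\frac{\alpha_{J_1}}{w(J_1)}\frac{\alpha_{J_2}}{w(J_2)}\alpha_{J_3}\le6(A2^{-b})^3w(\Omega_b).
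\]
Put $m_b=4^{-b}w(\Omega_b)$. Then $\|U_b\|_{L^3(w)}\le2A2^{-b/3}m_b^{1/3}$, and H\"older's inequality on $\Omega_b$ gives $\|U_b\|_{L^{3/2}(w)}\le2A2^{b/3}m_b^{2/3}$. For $b\ge b'$ it follows that
\[
\int U_bU_{b'}w\le4A^22^{-(b-b')/3}(m_b+m_{b'}).
\]
Summing completes the proof.
\end{proof}

\begin{proposition}\label{p.testing}
The numbers $\alpha_J=\delta_J\sigma\,\delta_Jw\,|J|$ satisfy \eqref{e.testing}, and its version with $w$ and $\sigma$ interchanged, with $A\lesssim K\ell(K)^{1/2}$.
\end{proposition}

\begin{proof}
By symmetry it is enough to prove \eqref{e.testing}. Fix $I$ and let
\[
\cB_b=\{J\subseteq I:2^b\le\av w_J<2^{b+1}\}.
\]
With $U_b$ and $\Omega_b$ as in Lemma \ref{l.orth}, we have to estimate $\int(\sum_bU_b)^2w$. Write $\alpha_J=x_Jy_J$, where
\[
x_J^2=(\delta_J\sigma)^2w(J),\qquad y_J^2=(\delta_Jw)^2|J|/\av w_J .
\]

We claim that, for every $L$ and $b$,
\begin{equation}\label{e.ycarl}
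\sum_{J\in\cB_b,\ J\subseteq L}y_J^2\lesssim w(L).
\end{equation}
The function $B(t)=t/(1+2^{-b}t)$ is concave on $[0,\infty)$ and satisfies $0\le B(t)\le t$. So the differences
\[
|J|B(\av w_J)-\sum_{J'\text{ child of }J}|J'|B(\av w_{J'})
\]
are nonnegative, and their sum over $J\subseteq L$ telescopes to at most $w(L)$. If $J\in\cB_b$, all the averages involved lie in $[0,2^{b+3}]$, where $-B''\gtrsim2^{-b}$. The difference is then $\gtrsim y_J^2$, which proves \eqref{e.ycarl}.

We have $\int U_b\psi w=\sum_{J\in\cB_b}x_Jy_J\av\psi^w_J$. The Cauchy-Schwarz inequality, \eqref{e.ycarl} and Theorem \ref{t.embed}(a) therefore give $\|U_b\|_w^2\lesssim\sum_{J\in\cB_b}x_J^2$. By \eqref{e.basic},
\begin{equation}\label{e.near}
\sum_{|b-b'|<n}\int U_bU_{b'}w\le2n\sum_b\|U_b\|_w^2\lesssim nK^2\sigma(I).
\end{equation}

For $L\in\cB_b$, \eqref{e.basic} gives $\sigma(L)\le6K^24^{-b}w(L)$. Using \eqref{e.basic} again, together with \eqref{e.ycarl},
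\[
\sum_{J\in\cB_b,\ J\subseteq L}x_Jy_J\lesssim K\sigma(L)^{1/2}w(L)^{1/2}\lesssim K^22^{-b}w(L).
\]
So \eqref{e.packing} holds with a constant $O(K^2)$. By Jensen's inequality, $2^{-b}\le2/\av w_J\le2\av{\sigma^{1/2}}_J^2$ for $J\in\cB_b$. Consequently
\[
\sum_b4^{-b}w(\Omega_b)\le2\int\sum_b2^{-b}1_{\Omega_b}\lesssim\int M_\cQ(\sigma^{1/2}1_I)^2\lesssim\sigma(I).
\]
Lemma \ref{l.orth} and \eqref{e.near} now give
\[
\int\Big(\sum_bU_b\Big)^2w\lesssim\big(nK^2+2^{-n/3}K^4\big)\sigma(I).
\]
It remains to choose $n=1+\lceil6\log_2K\rceil$.
\end{proof}

\subsection{Boundedness of the form $\Lambda$}

Write $f=\phi\sigma$ and $g=\psi w$, so that $\|\phi\|_\sigma=\|f\|_w$ and $\|\psi\|_w=\|g\|_\sigma$. Put $\phi_I=\av\phi^\sigma_I$ and $\psi_I=\av\psi_I^w$. On a child $J$ of $I$,
\[
D_If-\phi_ID_I\sigma=(\phi_J-\phi_I)\av\sigma_J .
\]
Let $a_I=\av{|D_If-\phi_ID_I\sigma|^2}_I^{1/2}$ and $a_I'=\av{|D_Ig-\psi_ID_Iw|^2}_I^{1/2}$. Since $\av\sigma_J\le4\av\sigma_I$, orthogonality of martingale differences in $L^2(\sigma)$ gives the first inequality below, and the second is symmetric:
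\begin{equation}\label{e.aI}
\sum_I\frac{a_I^2|I|}{\av\sigma_I}\le4\|f\|_w^2,\qquad\sum_I\frac{(a_I')^2|I|}{\av w_I}\le4\|g\|_\sigma^2 .
\end{equation}
By the triangle inequality,
\[
\Lambda(f,g)\le\sum_Ia_I\,\delta_Ig\,|I|+\sum_I|\phi_I|\,\delta_I\sigma\,a_I'|I|+\sum_I|\phi_I\psi_I|\,\delta_I\sigma\,\delta_Iw\,|I| .
\]
By \eqref{e.aI}, the first sum is at most $2\|f\|_w\|Sg\|_\sigma\le2K\|f\|_w\|g\|_\sigma$. The second is at most
\[
2\|g\|_\sigma\Big(\sum_I\phi_I^2(\delta_I\sigma)^2w(I)\Big)^{1/2}\le4K\|f\|_w\|g\|_\sigma ,
\]
by \eqref{e.basic} and Theorem \ref{t.embed}(a). The third is controlled by Proposition \ref{p.testing} and Theorem \ref{t.embed}(b). This proves \eqref{e.sqL}.

\subsection{Boundedness of the Maximal function}

Let $f\ge0$ and put
\[
f_k=\sum_{|I|=4^{-k}}\av f_I1_I,\qquad F_k=\max_{j\le k}f_j,\qquad \rho_k=F_k-f_k,\qquad d_k=f_{k+1}-f_k .
\]
Then $\rho_0=0$ and $\rho_{k+1}=(\rho_k-d_k)_+$. Squaring and summing, we get the pointwise inequality
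\[
\rho_n^2\le\sum_{k<n}d_k^2-2\sum_{k<n}\rho_kd_k .
\]
Apply the notation of the previous subsection to the bounded function $\psi=F_n$. If $|I|=4^{-k}$ with $k<n$, then $\rho_k$ is constant on $I$, with value in $[0,\psi_I]$. Also $\int_Id_kw=\int D_If\,D_Iw$. Therefore
\[
\|\rho_n\|_w^2\le4\|Sf\|_w^2+2\sum_I\delta_If\,\psi_I\,\delta_Iw\,|I| .
\]
Since $\psi_I\delta_Iw\le\delta_I(\psi w)+a_I'$, the estimates \eqref{e.sqL} and \eqref{e.aI} give
\[
\|F_n-f_n\|_w^2\lesssim K^2\|f\|_w^2+K\ell(K)^{1/2}\|f\|_w\|F_n\|_w .
\]
By \eqref{e.basic} and the Cauchy-Schwarz inequality, $\|f_n\|_w^2\le6K^2\|f\|_w^2$. As $\|F_n\|_w$ is finite, we conclude that $\|F_n\|_w\lesssim K\ell(K)^{1/2}\|f\|_w$. Letting $n\to\infty$ proves \eqref{e.sqM}.

\subsection{Boundedness of sparse forms}

Following \cite{LPR}, split $\cS$ into subfamilies on which $2^k\le\av w_J\av\sigma_J<2^{k+1}$. By \eqref{e.basic} there are $O(\ell(K))$ of them. Fix one, and let $\alpha_J=\av w_J\av\sigma_J|J|$ for its members and $\alpha_J=0$ otherwise.

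Given $I$, let $\cB_b$ consist of the members $J\subseteq I$ with $2^b\le\av w_J<2^{b+1}$. Sparseness gives \eqref{e.packing} with $A=2^{k+1}C_0$. On $\Omega_b$ we have $M_\cQ(\sigma1_I)\ge2^{k-b-1}$. Lemma \ref{l.orth} with $n=0$ and \eqref{e.sqM} yield
\[
\int\Big(\sum_bU_b\Big)^2w\lesssim C_0^2\sum_b4^{k-b}w(\Omega_b)\lesssim C_0^2\int M_\cQ(\sigma1_I)^2w\lesssim C_0^2K^2\ell(K)\,\sigma(I).
\]
The same holds with $w$ and $\sigma$ interchanged. Theorem \ref{t.embed}(b) and summation over $k$ give \eqref{e.sqS}. Theorem \ref{t.square} is proved.

\section{Lattice valued case: Proof of Theorem \ref{t.lattice}}

We use the following standard facts, all in \cite[Chapters 4 and 5]{HNVW}.
\begin{enumerate}
\item UMD spaces are reflexive.
\item $\beta_{p',X^*}=\beta_{p,X}$ and $\hbar_{p',X^*}=\hbar_{p,X}$.
\item $\beta_{p,X}$ can be computed on dyadic martingales.
\item The conjugation operator on $L^p(\mathbb T;X)$ has norm $\hbar_{p,X}$.
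\end{enumerate}

We may assume $\kappa<\infty$. By \eqref{e.BB}, $X$ is then UMD, hence reflexive, and simple functions are dense in it. It is therefore enough to consider functions with values in the span of finitely many disjoint indicator functions. This span is preserved by all our operators, and passing to it does not increase $\kappa$. From now on, $X$ is $\R^d$ with a lattice norm, $f=(f_1,\dots,f_d)$, and no constant depends on $d$ or $p$. Put
\[
Y=L^p([0,1);X),\qquad Y'=L^{p'}([0,1);X^*).
\]
These are Banach function spaces over $[0,1)\times\{1,\dots,d\}$. Absolute values, squares and the operator $S$ act coordinatewise.

For $I\in\cQ$, let $e_{I,1},e_{I,2},e_{I,3}$ be the functions supported on $I$ whose values on its four children are $(1,1,-1,-1)$, $(1,-1,1,-1)$ and $(1,-1,-1,1)$. With $c_{I,j}(f)=\av{fe_{I,j}}_I$, we have
\[
D_If=\sum_jc_{I,j}(f)e_{I,j},\qquad(\delta_If)^2=\sum_jc_{I,j}(f)^2 .
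\]

\subsection{Boundedness of the square function}

The next proposition is what distinguishes $L^p(\R;X)$ from a weighted space. Its second half uses Bourgain's transference argument \cite{Bo83}; related linear estimates for decoupling constants are in \cite{OY}.

\begin{proposition}\label{p.S}
We have $\|S\|_Y+\|S\|_{Y'}\lesssim\kappa$.
\end{proposition}

\begin{proof}
By (2) it is enough to treat $Y$. Conditional expectations are contractions on $Y$, so we may assume that $f$ has mean zero and is constant on the intervals of length $4^{-n}$. Let $\varepsilon_k$ be independent random signs. Khintchine's inequality in each coordinate gives, for $y_k\in X$,
\begin{equation}\label{e.khin}
\Big\|\Big(\sum_ky_k^2\Big)^{1/2}\Big\|_X\lesssim\mathbb E\Big\|\sum_k\varepsilon_ky_k\Big\|_X .
\end{equation}

\emph{The bound by $\beta_{p,X}$.} Fix $j$. Between each generation of $\cQ$ and the next, insert the partition into the sets $\{e_{I,j}=\pm1\}$. In this finer filtration, the functions $\sum_{|I|=4^{-k}}c_{I,j}(f)e_{I,j}$ are among the martingale differences of $f$. By \eqref{e.khin},
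\[
\Big\|\Big(\sum_Ic_{I,j}(f)^21_I\Big)^{1/2}\Big\|_Y\lesssim\beta_{p,X}\|f\|_Y .
\]
Now sum over $j=1,2,3$.

\emph{The bound by $\hbar_{p,X}$.} Realize $f$ on $\mathbb T^n$ by letting the $k$th digit in base $4$ be the quarter of the circle that contains $\theta_k$. Then $f=\sum_kd_k(\theta_1,\dots,\theta_k)$, where $d_k$ has mean zero in $\theta_k$. Let $\tilde d_k$ be its conjugate function in $\theta_k$. For all signs $\varepsilon_k$,
\begin{equation}\label{e.bourgain}
\Big\|\sum_k\varepsilon_k\tilde d_k\Big\|_{L^p(\mathbb T^n;X)}\le\hbar_{p,X}\|f\|_Y .
\end{equation}
To see this, replace the $d_k$ by Fej\'er means, and substitute $\theta_k+\varepsilon_kN_kt$ for $\theta_k$, where the positive integers $N_k$ increase rapidly. Conjugation in $t$ then sends $d_k$ to $\varepsilon_k\tilde d_k$. Apply (4) in $t$, integrate in $\theta$, and pass to the limit.

By \eqref{e.khin} and \eqref{e.bourgain}, the function $G=(\sum_k\tilde d_k^2)^{1/2}$ has norm $\lesssim\hbar_{p,X}\|f\|_Y$ in $L^p(\mathbb T^n;X)$.

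Consider the three dimensional space of scalar functions $h$ on $\mathbb T$ that have mean zero and are constant on each quarter. For each quarter $A$, the map $h\mapsto\int_A|\tilde h|$ is a norm on this space. Indeed, if it vanishes, then the $H^2$ function $h+i\tilde h$ is constant on an arc, hence constant, hence zero. Thus $\av{|\tilde h|}_A\ge c\|h\|_{L^2(\mathbb T)}$ with an absolute $c>0$.

Let $\mathcal E$ be the conditional expectation with respect to all $n$ digits. The last inequality says that $\mathcal E|\tilde d_k|\ge c\sum_{|I|=4^{1-k}}\delta_If\,1_I$. By Minkowski's inequality, $\mathcal EG\ge c\,Sf$. Since $\mathcal E$ is a contraction on $L^p(\mathbb T^n;X)$, we get $\|Sf\|_Y\lesssim\hbar_{p,X}\|f\|_Y$.
\end{proof}

\subsection{Boundedness of the model forms}

\begin{proposition}\label{p.forms}
Let $f\in Y$ and $g\in Y'$, and let $\cS_1,\dots,\cS_d$ be $C_0$-sparse families. Then
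\begin{align}
\sum_i\Lambda(f_i,g_i)+\sum_i\int|g_i|\,M_\cQ f_i&\lesssim\kappa\,\ell(\kappa)^{1/2}\|f\|_Y\|g\|_{Y'},\label{e.latL}\\
\sum_i\Lambda_{\cS_i}(f_i,g_i)&\lesssim C_0\,\kappa\,\ell(\kappa)^{3/2}\|f\|_Y\|g\|_{Y'} .\label{e.latS}
\end{align}
\end{proposition}

\begin{proof}
The linear map $\mathbf Sh=\big(\av h_{[0,1)},(c_{I,j}(h)1_I)_{I,j}\big)$ is an isometry of $L^2$ into $L^2(\ell^2)$, and $|\mathbf Sh|=Sh$. Define $R(h,h')=(\mathbf S^*h',\mathbf Sh)$ on functions with values in $\R\oplus\ell^2$. By Proposition \ref{p.S} and duality, $R$ satisfies the hypothesis of Lemma \ref{l.factor} on $Y$ with $K\lesssim\kappa$.

Let $v=(v_1,\dots,v_d)$ be the weight which the lemma attaches to $f$ and $g$. Testing on functions supported in one coordinate, we see that $\mathbf S$ and $\mathbf S^*$ have norm $O(\kappa)$ in $L^2(v_i)$. By duality,
\[
\|S\|_{L^2(v_i)}+\|S\|_{L^2(1/v_i)}\lesssim\kappa\qquad(1\le i\le d).
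\]
Apply Theorem \ref{t.square} to each $v_i$, and use
\[
\sum_i\|f_i\|_{L^2(v_i)}\|g_i\|_{L^2(1/v_i)}\le\|f\|_{L^2(v)}\|g\|_{L^2(1/v)}\le4\|f\|_Y\|g\|_{Y'} .\qedhere
\]
\end{proof}

By a $4$-adic grid we mean the family formed by every second generation of a dyadic grid on $\R$. Any finite subfamily of it is contained in finitely many disjoint intervals of the grid. Rescaling each of these to $[0,1)$ and using H\"older's inequality and monotone convergence, we see that Proposition \ref{p.forms} holds on $\R$ for every $4$-adic grid.

\subsection{The UMD constant and the Hilbert transform}

Let $h_I$ denote the $L^2$-normalized Haar functions, and $I_\pm$ the halves of $I$. The range of $D_I$ is spanned by $h_I$, $h_{I_-}$ and $h_{I_+}$. A dyadic martingale transform $T_\varepsilon$ maps this space isometrically onto itself. So, for $f$ of mean zero, $|\langle T_\varepsilon f,g\rangle|\le\sum_i\Lambda(f_i,g_i)$. By (3) and \eqref{e.latL},
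\[
\beta_{p,X}\lesssim\kappa\,\ell(\kappa)^{1/2}.
\]

Petermichl's representation of $H$ as an average of translated and dilated dyadic shifts \cite{Pe,PP} gives $\hbar_{p,X}\lesssim\|\mathrm{Sh}\|_{L^p(\R;X)}$, where
\[
\mathrm{Sh}\,f=\sum_{I\text{ dyadic}}\langle f,h_I\rangle(h_{I_-}-h_{I_+}).
\]
Split this sum according to the parity of $\log_2|I|$. Each part runs over a $4$-adic grid, and its pairing with $g$ is at most $\sqrt2\sum_i\Lambda(f_i,g_i)$, with $\Lambda$ taken over that grid. By \eqref{e.latL},
\[
\hbar_{p,X}\lesssim\kappa\,\ell(\kappa)^{1/2}.
\]
This proves \eqref{e.linear}.

\subsection{The Maximal function and Calder\'on-Zygmund operators}

By the one-third trick there are two $4$-adic grids such that every interval $Q$ lies in an interval $\hat Q$ of one of them with $|\hat Q|\lesssim|Q|$. So $M$ is dominated by the sum of the two corresponding maximal operators, and \eqref{e.latL} gives the first estimate in \eqref{e.latticeMT}.

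Finally, let $f$ be bounded and compactly supported. By sparse domination, see \cite{Le16}, for each $i$ there is a family of intervals $Q$, with pairwise disjoint subsets $E_Q\subset Q$ satisfying $|E_Q|\gtrsim|Q|$, such that
\[
|Tf_i|\le C_T\sum_Q\av{|f_i|}_Q1_Q\quad\text{a.e.}
\]
Replace each $Q$ by $\hat Q$. For every interval $L$ we have $\sum_{\hat Q\subseteq L}|\hat Q|\lesssim\sum_{Q\subseteq L}|E_Q|\le|L|$. So each $\hat Q$ occurs a bounded number of times, and in each of the two grids these intervals form a $C_0$-sparse family with an absolute $C_0$. The second estimate in \eqref{e.latticeMT} now follows from \eqref{e.latS}. This completes the proof of Theorem \ref{t.lattice}.

\end{document}
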